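\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\bbr{\mathbb R}
\def\bbc{\mathbb C}
\def\E{\mathbb E}
\def\PP{\mathbb P}
\def\sgn{\operatorname{sgn}}
\def\om{\omega}
\def\Om{\Omega}
\def\vp{\varphi}
\def\ve{\varepsilon}
\def\lam{\lambda}
\def\lv{{\boldsymbol\lambda}}
\def\one{\mathbf 1}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[The Dedieu--Shub problem for real matrices]
{Composite Power Functions and the Dedieu--Shub Problem for Real Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dedieu and Shub proved that, for a unitarily invariant measure on $GL(n,\bbc)$, the mean logarithms of the moduli of the eigenvalues dominate the Lyapunov exponents of the random product. They asked for the analogous result on $GL(n,\bbr)$. We prove it, in every dimension and with the optimal constant $1$, for the top exponent and for the sum of the positive exponents. For the sum of the $k$ largest exponents we obtain it when $\min(k,n-k)\le 2$, hence for all $k$ when $n\le 5$. For the remaining $k$ we obtain it up to the additive constant $1/2$. The main tool is an exact description of the spectrum in the triangular coordinates associated with the composite power function.
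\end{abstract}

\maketitle

\centerline{CONTENTS}

1. Introduction.

2. Preliminaries.

3. A finite model of the spectrum.

4. The spectrum in triangular coordinates.

5. The extreme exponents.

6. Sums of exponents.

7. Appendix.

\section{Introduction}

\subsection{History and motivation} We first describe the problem and then the method.

{\bf 1.} Let $n\ge2$, and let $\mu$ be a probability measure on $GL(n,\bbr)$. Throughout the paper, $\log\|A\|$ and $\log\|A^{-1}\|$ are assumed to be $\mu$-integrable. The {\it random exponents} $r_1\ge\dots\ge r_n$ are the Lyapunov exponents of the product of independent matrices $A_1,A_2,\dots$ with law $\mu$. By \cite{FuK},
\be\label{lyap}
r_1+\dots+r_k=\lim_{N\to\infty}N^{-1}\,\E\log\|{\textstyle\bigwedge}^k(A_N\cdots A_1)\|.
\ee
If one chooses a single matrix $A$ and iterates it, the exponents are the logarithms $\ell_1(A)\ge\dots\ge\ell_n(A)$ of the moduli of its eigenvalues. Their averages $m_j=\int\ell_j\,d\mu$ are the {\it mean exponents}.

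Dedieu and Shub \cite{DS} proved that, for unitarily invariant measures on $GL(n,\bbc)$,
\be\label{DSk}
m_1+\dots+m_k\ge r_1+\dots+r_k,\qquad 1\le k\le n,
\ee
and therefore, with $t_+=\max(t,0)$,
\be\label{DS+}
\int\sum_{j=1}^n\ell_j(A)_+\,d\mu(A)\ge\sum_{j=1}^n(r_j)_+ .
\ee
These inequalities are the linear model for a program in smooth dynamics. Its aim is to deduce that individual members of a rich family of maps have positive exponents from the same property of random compositions; see \cite{BPSW,LSSW}. Derivatives of diffeomorphisms are real matrices. Accordingly, it was asked in \cite{BPSW,DS} whether such inequalities hold for orthogonally invariant measures on $GL(n,\bbr)$, if necessary with a constant factor.

{\bf 2.} For $SL(2,\bbr)$ and rotation invariant $\mu$, Avila and Bochi \cite{AB} showed that $m_1=r_1$. They did so by proving that an inequality of Herman \cite{He} is an identity. For $n\ge3$ and $\det A=1$, Rivin \cite{Ri} bounded the mean of $\ell_1(uA)$, $u\in O(n)$, from below by $c_n\log\|A\|$ with some $c_n>0$. The closest earlier result known to us is due to Armentano, Chinta, Sahi, and Shub \cite{ACSS}. Using spherical polynomials, they obtained
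\be\label{acss}
\int(\ell_1+\dots+\ell_k)_+\,d\mu\ge\binom nk^{-1}(r_1+\dots+r_k)_+
\ee
for $O(n)$-invariant $\mu$. For the top exponent, the factor in (\ref{acss}) is $1/n$. The asymptotic agreement of the two kinds of exponents for long products was proved by Reddy \cite{Re}.

{\bf 3.} In the complex case the distribution of the moduli is well understood. For Gaussian matrices, Kostlan \cite{Ko} found that the set of moduli has the same law as the set of diagonal entries of the triangular factor in the Gram--Schmidt decomposition. General bi-unitarily invariant matrices were treated by Kieburg and K\"osters \cite{KK}. A real matrix has a random number of non-real eigenvalues and may have no invariant line. The joint density of the eigenvalues of a real Gaussian matrix was found in \cite{LS,Ed}, and that of products of such matrices in \cite{FI}. We shall need a real counterpart of Kostlan's theorem for arbitrary singular values.

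{\bf 4.} Our method has points in common with Rubin's work \cite{Ru} on cosine transforms. There, integrals of powers of determinants over Stiefel manifolds are lifted to the ambient matrix space, where they can be computed in two systems of coordinates. In addition, the scalar exponent is replaced by the vector exponent of the composite power function.

Similar devices appear here. The right-hand side of (\ref{DSk}) is the $\mu$-average of the derivative at $\alpha=0$ of
\[
\int_{V_{n,k}}\det(v'A'Av)^{\alpha/2}\,d_*v,
\]
where $V_{n,k}$ is the Stiefel manifold. We include this function in the family with exponent $\lv\in\bbc^n$. Once lifted to the matrix space, that family is the Mellin transform of a nonnegative symmetric function $F$. We then express the law of the spectrum through the same $F$. This turns the problem into a question about finite sets of real numbers.

\subsection{Plan of the paper and main results} We call $\mu$ {\it $SO(n)$-invariant} or {\it $O(n)$-invariant} if it is preserved by left multiplication by the respective group. Invariant probability measures are denoted by $d_*u$ and $d_*v$.

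Section 2 collects the integration formulas that we need. In Section 3 we attach a random spectrum to every finite set of real numbers and prove a recurrence relation for it (Theorem \ref{rec}). In Section 4 we show that spectra of bi-invariant random matrices are mixtures of these finite models. Section 5 contains the proof of the following statement.

\begin{theorem}\label{main1}
If $\mu$ is $SO(n)$-invariant, then $m_1\ge r_1$ and $m_n\le r_n$. In particular, for every $A\in GL(n,\bbr)$ the spectral radius $\rho$ satisfies
\be\label{top}
\int_{SO(n)}\log\rho(uA)\,d_*u\ge\int_{S^{n-1}}\log|Av|\,d_*v .
\ee
Moreover, for every continuous nondecreasing function $\vp$,
\be\label{stoch}
\int_{O(n)}\vp(\rho(uA))\,d_*u\ge\int_{S^{n-1}}\vp(|Av|)\,d_*v .
\ee
For $O(n)$-invariant $\mu$, the equality $m_1=r_1$ holds if and only if $\mu$-almost every matrix is a multiple of an orthogonal one.
\end{theorem}

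The next two theorems are proved in Section 6.

\begin{theorem}\label{main2}
If $\mu$ is $SO(n)$-invariant and $\vp:\bbr\to\bbr$ is convex, then
\[
\int\sum_{j=1}^n\vp(\ell_j(A))\,d\mu(A)\ge\sum_{j=1}^n\vp(r_j).
\]
In particular, {\rm(\ref{DS+})} holds on $GL(n,\bbr)$ for every $n$.
\end{theorem}

The right-hand sides of (\ref{top}) and (\ref{DS+}) cannot be multiplied by a factor greater than $1$. Indeed, let $\mu$ be the law of $uA$ with $A=\operatorname{diag}(e^s,1,\dots,1)$, $s>0$. Then both left-hand sides are at most $s$, and both right-hand sides are at least $s-O(1)$.

\begin{theorem}\label{main3}
Let $\mu$ be $O(n)$-invariant.

\noindent{\rm(i)} Inequality {\rm(\ref{DSk})} holds if $\min(k,n-k)\le2$. In particular, it holds for all $k$ when $n\le5$.

\noindent{\rm(ii)} For all $n$ and $k$,
\[
m_1+\dots+m_k\ge r_1+\dots+r_k-1/2 .
\]
\end{theorem}

Thus the problem is settled for the top exponent and for the sum of the positive exponents. For $3\le k\le n-3$ we do not prove (\ref{DSk}) itself. In that range our estimate has an absolute additive error, where (\ref{acss}) has a binomial factor.

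An integral over $2\times2$ matrices, which is used in Section 4, is evaluated in the Appendix.

\section{Preliminaries}

\subsection{Notation and conventions} We write $dx$ for the Lebesgue measure on real $n\times n$ matrices and $x'$ for the transpose of $x$. A function $f$ is {\it bi-invariant} if $f(uxv)=f(x)$ for all $u,v\in O(n)$. Let $du$ be the invariant measure on $O(n)$ given by the entries of $u'du$ below the diagonal. Its total mass is denoted by $\sigma_n$, so that $\sigma_1=2$ and $\sigma_2=4\pi$. For a list $\Lambda=(\lam_1,\dots,\lam_n)$ of complex numbers we put
\[
\Delta(\Lambda)=\prod_{i<j}|\lam_i-\lam_j| .
\]

\begin{lemma}\label{qr} {\rm(See \cite[Chapter 2]{Mu}, \cite[Section 2]{Ru}.)}
Every $x\in GL(n,\bbr)$ factors uniquely as $x=ut$, where $u\in O(n)$ and $t$ is upper triangular with positive diagonal. In these coordinates,
\[
dx=\prod_{j=1}^n t_{j,j}^{\,n-j}\,\prod_{i\le j}dt_{i,j}\;du .
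\]
\end{lemma}

We set $h_j(x)=\log t_{j,j}$ and $h(x)=(h_1(x),\dots,h_n(x))$. Both $|h_j(x)|$ and $|\ell_j(x)|$ are bounded by $\max(\log\|x\|,\log\|x^{-1}\|)$.

The second system of coordinates is the real Schur decomposition; cf. \cite{Ed}.

\begin{lemma}\label{schur}
Let $n=l+2m$. Let $X_m$ be the set of matrices with simple spectrum and exactly $l$ real eigenvalues. Let $Y_m$ be the set of block upper triangular matrices $y$ having $l$ diagonal blocks of size $1$, followed by $m$ blocks of size $2$ with non-real eigenvalues $z_j,\bar z_j$. If $g\ge0$ is invariant under orthogonal conjugation, then
\[
\int_{X_m}g(x)\,dx=\frac{\sigma_n}{l!\,m!\,2^l(4\pi)^m}\int_{Y_m}g(y)\,
\frac{\Delta(\operatorname{spec}y)}{\prod_{j}|z_j-\bar z_j|}\,dy .
\]
\end{lemma}

\begin{proof}
Put $L=O(1)^l\times O(2)^m$, and consider the map $(u,y)\mapsto uyu'$ on $O(n)\times_LY_m$. A point of $X_m$ has $l!\,m!$ preimages, one for each ordering of its real eigenvalues and of its conjugate pairs.

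The differential at $(I,y)$ is $(\xi,\eta)\mapsto[\xi,y]+\eta$. Here $\xi$ is skew-symmetric with zero diagonal blocks, and $\eta$ is block upper triangular. Modulo block upper triangular matrices, $[\xi,y]$ depends only on the blocks $\xi_{j,i}$ with $j>i$. This dependence is triangular, with diagonal parts
\[
\xi_{j,i}\mapsto\xi_{j,i}\,y_{i,i}-y_{j,j}\,\xi_{j,i}.
\]
Hence the Jacobian is the product of $|\lam-\lam'|$ over the pairs of eigenvalues belonging to different blocks. Since $O(n)/L$ has volume $\sigma_n/(2^l(4\pi)^m)$, the area formula gives the result.
\end{proof}

\subsection{The composite power function} For $\lv\in\bbc^n$, the composite power of the positive definite matrix $x'x=t't$ is
\[
(x'x)^{\lv}=\prod_jt_{j,j}^{\lam_j}=e^{\lv\cdot h(x)};
\]
see \cite{FK,Ru}. Consider the entire function
\[
S_{\lv}(A)=\int_{O(n)}(u'A'Au)^{\lv}\,d_*u .
\]
Let $f\ge0$ be bi-invariant. For $a\in(0,\infty)^n$, let $F(a)$ be the integral of $f$ over all upper triangular matrices with diagonal $a$. By Lemma \ref{qr},
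\be\label{mellin}
\int f(x)\Psi(h(x))\,dx=\sigma_n\int_{(0,\infty)^n}F(a)\,\Psi(\log a)\prod_{j}a_j^{\,n-j}\,da
\ee
for every $\Psi\ge0$. The choice $\Psi(h)=e^{\lv\cdot h}$ shows that $\int fS_{\lv}\,dx$ is a Mellin transform of $F$. The next lemma is the classical functional equation of $S_{\lv}$ (symmetry in the variables $\lam_j-j$), written in terms of $F$.

\begin{lemma}\label{sym}
The function $F$ is symmetric.
\end{lemma}

\begin{proof}
Fix $j$ and integrate first over all entries above the diagonal except $t_{j,j+1}$. The result is a bi-invariant function of the $2\times2$ diagonal block in rows $j$ and $j+1$. The singular values of this block are determined by $a_ja_{j+1}$ and $a_j^2+a_{j+1}^2+t_{j,j+1}^2$. Both quantities are symmetric in $a_j$ and $a_{j+1}$.
\end{proof}

The random exponents are the averaged first derivatives of $S_{\lv}$ at $\lv=0$. This is well known; cf. \cite{Ne,DS}.

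\begin{lemma}\label{rk}
If $\mu$ is $SO(n)$-invariant, then
\[
r_k=\int\!\!\int_{O(n)}h_k(Au)\,d_*u\,d\mu(A).
\]
\end{lemma}

\begin{proof}
Let $J(B,V)$ be the factor by which a matrix $B$ multiplies volume on a $k$-dimensional subspace $V$. If $V_B$ is spanned by the first $k$ right singular vectors of $B$, then
\[
|\cos(V,V_B)|\;\|{\textstyle\bigwedge}^kB\|\le J(B,V)\le\|{\textstyle\bigwedge}^kB\| .
\]
The logarithm of the cosine is integrable over the Grassmannian. So in (\ref{lyap}) we may replace the norm by $J(A_N\cdots A_1,V_0)$, where $V_0$ is uniformly distributed and independent of the $A_j$.

This quantity equals $\prod_jJ(A_j,V_{j-1})$ with $V_j=A_jV_{j-1}$. Each $V_{j-1}$ is uniformly distributed and independent of $A_j$. Thus $r_1+\dots+r_k=\E\log J(A_1,V_0)$. Finally, $\log J(A,V)=h_1(Au)+\dots+h_k(Au)$ when $V$ is spanned by the first $k$ columns of $u$.
\end{proof}

\section{A Finite Model of the Spectrum}

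\subsection{Definitions and symmetries} Let $H$ be a set of $n$ distinct real numbers. In this section $n=0$ and $n=1$ are allowed in the definitions. We introduce two random objects.

The first is a random ordering $h=(h_1,\dots,h_n)$ of $H$, with probabilities
\be\label{order}
\frac1{Z(H)}\exp\Big(\sum_{j=1}^n(n-j)h_j\Big).
\ee
The normalizing factor satisfies
\be\label{Zrec}
Z(\emptyset)=1,\qquad Z(H)=\sum_{c\in H}e^{(n-1)c}Z(H\setminus\{c\}).
\ee
Given $h_1$, the sequence $(h_2,\dots,h_n)$ is the random ordering of $H\setminus\{h_1\}$.

The second is a random configuration. A {\it configuration} $\om$ on $H$ is a partition of $H$ into {\it pairs} and {\it singles}, together with a sign $s(b)=\pm1$ for every single $b$. Its {\it levels} $\ell_1(\om)\ge\dots\ge\ell_n(\om)$ are obtained from $H$ by replacing both members of each pair by their arithmetic mean. We write $\sgn\om$ for the product of the signs.

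Choose an angle $\theta\in(0,\pi)$ for each pair. Let $\Lambda$ be the list consisting of the numbers $s(b)e^b$ for the singles $b$, and of the numbers $e^{(b+c)/2\pm i\theta}$ for the pairs $\{c<b\}$. If $\om$ has $l$ singles and $m$ pairs, its weight is
\be\label{weight}
w(\om)=2^{-l}\int_{(0,\pi)^m}\Delta(\Lambda)\prod_{\{c<b\}}\kappa(b-c,\theta_{c,b})\,d\theta_{c,b},
\ee
where, for $\tau>0$,
\be\label{kappa}
\kappa(\tau,\theta)=\frac1\pi\sum_{j=1,3,5,\dots}e^{-j\tau/2}\sin j\theta
=\frac1{2\pi}\,\frac{\cosh(\tau/2)\,\sin\theta}{\sinh^2(\tau/2)+\sin^2\theta}.
\ee
The second expression shows that $w(\om)>0$. The first one gives, for $z=e^{(b+c)/2+i\theta}$ and integers $q>p$,
\be\label{mom}
\int_0^\pi2\operatorname{Im}(z^q\bar z^{\,p})\,\kappa(b-c,\theta)\,d\theta=
\begin{cases}e^{qc+pb},&q-p\ \text{odd},\\0,&q-p\ \text{even}.\end{cases}
\ee
The random configuration is chosen with probability proportional to $w$. We use $\E_H$ and $\PP_H$ for both random objects. No coupling between them is implied.

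The model has two symmetries, both evident from (\ref{order})--(\ref{kappa}).

{\it Change of signs.} Reversing all signs preserves $w$; replace $\theta$ by $\pi-\theta$.

{\it Inversion.} Replacing every $b\in H$ by $-b$, while keeping the signs, inverts the list $\Lambda$. It multiplies all weights by the same number. Hence it carries the random configuration on $H$ to that on $-H$. The random ordering of $-H$ is $(-h_n,\dots,-h_1)$.

\subsection{The basic recurrence relation} For a single $b$ of $\om$, put $\ve(b)=\ve_\om(b)=(-1)^j$, where $j$ is the number of singles that are larger than $b$ and have the same sign. For every real $u$ and every sign $s$,
\be\label{parity}
1-2\sum_{b>u,\ s(b)=s}\ve(b)=(-1)^{\#\{b>u\,:\ s(b)=s\}} .
\ee
Sums involving $\ve(b)$ always run over singles.

Let $c\in H$, and let $\om$ be a configuration on $H\setminus\{c\}$. Denote by $\om^{c,s}$ the configuration obtained by adding $c$ as a single with sign $s$. If $b>c$ is a single of $\om$, denote by $\om^{cb}$ the configuration in which $b$ is replaced by the pair $\{c,b\}$. For a function $\Phi$ of configurations on $H$, define
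\be\label{T}
(T^s_c\Phi)(\om)=\Phi(\om^{c,s})+2\sum_{b>c,\ s(b)=s}\ve_\om(b)\,\big[\Phi(\om^{cb})-\Phi(\om^{c,s})\big],
\ee
\[
T_c=(T_c^++T_c^-)/2 .
\]

\begin{theorem}\label{rec}
The sum of the weights of all configurations on $H$ is $Z(H)$. Let $n\ge1$ and, given $h_1$, let $\om'$ be the random configuration on $H\setminus\{h_1\}$. Then
\be\label{rec1}
\E_H\Phi(\om)=\E\,(T_{h_1}\Phi)(\om').
\ee
Moreover, for $\delta=\pm1$ we have $\PP_H(\sgn\om=\delta)=1/2$ and
\be\label{rec2}
\E_H[\Phi(\om)\mid\sgn\om=\delta]=\E\,(T^{s}_{h_1}\Phi)(\om'),\qquad s=\delta\,\sgn\om'.
\ee
\end{theorem}

\begin{proof}
Let $\Om$ be a configuration on $H$. For almost all angles the members of $\Lambda$ are distinct, and Lagrange interpolation gives
\[
1=\sum_{\lam\in\Lambda}\frac{\lam^{n-1}}{\prod_{\lam'\ne\lam}(\lam-\lam')} .
\]
We insert this identity in the integral (\ref{weight}) for $w(\Om)$.

Consider the term $\lam=se^c$ coming from a single $c$. It equals $\prod_{\lam'\ne\lam}(1-\lam'/\lam)^{-1}$, so its sign is $\ve_\Om(c)$. Its product with $\Delta(\Lambda)$ is therefore $\ve_\Om(c)\,e^{(n-1)c}\Delta(\Lambda\setminus\{\lam\})$. Writing $\Om=\om^{c,s}$, we see that its contribution to $w(\Om)$ is
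\be\label{c1}
\tfrac12\,e^{(n-1)c}\,\ve_\Om(c)\,w(\om).
\ee

Now consider the two terms $z,\bar z$, $\operatorname{Im}z>0$, coming from a pair $\{c<b\}$. Let $\Lambda_0=\Lambda\setminus\{z,\bar z\}$. Let $Q$ be the real monic polynomial of degree $n-2$ with roots $\Lambda_0$. Since $\Delta(\Lambda)=\Delta(\Lambda_0)\,|z-\bar z|\,|Q(z)|^2$, the sum of the two terms, multiplied by $\Delta(\Lambda)$, is
\[
\Delta(\Lambda_0)\cdot2\operatorname{Im}\big(z^{n-1}Q(\bar z)\big).
\]
All exponents in $Q$ are less than $n-1$. Hence, by (\ref{mom}), integration over the angle of this pair yields
\[
\Delta(\Lambda_0)\,e^{(n-1)c}\cdot\frac12\sum_{s=\pm1}s^{n-2}Q(se^b).
\]
Let $\om_s$ be obtained from $\Om$ by replacing the pair by the single $b$ with sign $s$, so that $\Om=\om_s^{cb}$. Then $s^{n-2}Q(se^b)=\ve_{\om_s}(b)\,|Q(se^b)|$. Thus the contribution of the pair to $w(\Om)$ is
\be\label{c2}
e^{(n-1)c}\sum_{s=\pm1}\ve_{\om_s}(b)\,w(\om_s).
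\ee

By (\ref{parity}), the coefficient of $\Phi(\om^{c,s})$ in $(T_c\Phi)(\om)$ is $\ve_{\om^{c,s}}(c)/2$. The coefficient of $\Phi(\om^{cb})$ is $\ve_\om(b)$. Comparing with (\ref{c1}) and (\ref{c2}), we obtain
\[
\sum_\Om w(\Om)\Phi(\Om)=\sum_{c\in H}e^{(n-1)c}\sum_{\om\ \text{on}\ H\setminus\{c\}}w(\om)\,(T_c\Phi)(\om).
\]
Since $T_c1=1$, the total weight satisfies (\ref{Zrec}) and so equals $Z(H)$. Dividing by $Z(H)$, we get (\ref{rec1}).

All configurations on the right-hand side of (\ref{T}) have the sign $s\,\sgn\om$. The last two assertions therefore follow if we apply (\ref{rec1}) to $\one(\sgn\om=\delta)$ and to $\Phi\cdot\one(\sgn\om=\delta)$.
\end{proof}

\subsection{The distribution of pairs} Put
\[
\alpha_u(\om)=\sum_{b>u}\ve(b),\qquad u\in\bbr .
\]
Define $\ve^*(b)$ in the same way as $\ve(b)$, counting the smaller singles of the same sign instead of the larger ones.

\begin{lemma}\label{first}
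The function $T_c\alpha_u$ is the constant $\one(c>u)$. For every function $\psi$ on $H$,
\be\label{firstlast}
\E_H\sum_b\ve(b)\psi(b)=\E_H\psi(h_1),\qquad
\E_H\sum_b\ve^*(b)\psi(b)=\E_H\psi(h_n).
\ee
\end{lemma}

\begin{proof}
Let $\eta_s$ denote the right-hand side of (\ref{parity}), so that $\alpha_u=1-(\eta_++\eta_-)/2$. Clearly $T_c^{-s}\eta_s=\eta_s$. If $c>u$, then $\eta_s$ changes sign in every configuration occurring in $T_c^s$, and so $T_c^s\eta_s=-\eta_s$. If $c\le u$, it changes sign only in the configurations $\om^{cb}$ with $b>u$. In this case (\ref{parity}) gives
\[
T_c^s\eta_s=\eta_s+(1-\eta_s)(-2\eta_s)=2-\eta_s .
\]
Hence $T_c\eta_s=\one(c\le u)$, which proves the first claim.

Together with (\ref{rec1}), this gives the first equality in (\ref{firstlast}) for $\psi(b)=\one(b>u)$. Such functions span all functions on $H$. The second equality follows by inversion.
\end{proof}

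\begin{theorem}\label{pairs}
Let $\psi(c,b)$ be a function on $H\times H$ that vanishes for $c\ge b$. Let $\Phi(\om)$ be the sum of $\psi(c,b)$ over the pairs $\{c<b\}$ of $\om$. Then
\be\label{pairs1}
\E_H\Phi=\E_H\sum_{j=1}^{n-1}\psi(h_j,h_{j+1}).
\ee
Furthermore,
\be\label{pairs2}
\E_H[\Phi\mid\sgn\om=\delta]=\E_H\Phi+
\begin{cases}\delta\,\E_H\psi(h_1,h_n),&n\ \text{even},\\0,&n\ \text{odd}.\end{cases}
\ee
\end{theorem}

\begin{proof}
By (\ref{T}),
\[
(T_c^s\Phi)(\om')=\Phi(\om')+\sum_b\big(1+s\,s(b)\big)\,\ve(b)\,\psi(c,b).
\]
Averaging in $s$ and using (\ref{rec1}) and (\ref{firstlast}), we get $\E_H\Phi=\E\,\Phi(\om')+\E_H\psi(h_1,h_2)$. Induction on $n$ gives (\ref{pairs1}).

For odd $n$, the change of signs preserves $\Phi$ and reverses $\sgn\om$. This proves (\ref{pairs2}) in that case.

Let $n$ be even, and take $s=\delta\,\sgn\om'$. Then $s\,s(b)=\delta(-1)^j$, where $j$ is the number of negative singles of $\om'$ other than $b$. The number of all singles other than $b$ is even. Hence $j$ has the same parity as the number of singles, other than $b$, with the sign $s(b)$. It follows that $s\,s(b)\ve(b)=\delta\,\ve^*(b)$. It remains to apply (\ref{rec2}) and (\ref{firstlast}).
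\end{proof}

\section{The Spectrum in Triangular Coordinates}

We now compute integrals over the matrix space in the coordinates of Lemma \ref{schur} and compare the result with (\ref{mellin}).

\begin{theorem}\label{mix}
Let $X$ be a random matrix with a bi-invariant density $f$, and let $H=\{h_1(X),\dots,h_n(X)\}$.

\noindent{\rm(i)} The conditional law of $h(X)$, given $H$, is {\rm(\ref{order})}.

\noindent{\rm(ii)} Given $H$, let $\om$ be the random configuration on $H$. Then the vector $(\ell_j(X))$, the sign of $\det X$, and the number of real eigenvalues of $X$ have the same joint law as $(\ell_j(\om))$, $\sgn\om$, and the number of singles of $\om$.
\end{theorem}

\begin{proof}
Write $H_a=\{\log a_1,\dots,\log a_n\}$. By (\ref{mellin}) and Lemma \ref{sym},
\be\label{mix1}
\E\,\Psi(h(X))=\frac{\sigma_n}{n!}\int_{(0,\infty)^n}F(a)\,Z(H_a)\,\E_{H_a}\Psi(h)\,da .
\ee
This proves (i) and identifies the law of $H$.

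Let $\Phi\ge0$ be a function of the data listed in (ii). We apply Lemma \ref{schur} to $g=f\Phi$ and integrate over the blocks above the diagonal. This replaces $f$ by a function of the diagonal blocks which is bi-invariant in each block. In particular, it is even in each of the $l$ real eigenvalues.

Next we apply Lemma \ref{ell} to each of the $m$ blocks of size $2$. Every such block is replaced by two positive variables, taken in a prescribed order, and by an angle with the weight $\kappa$. The function $f$ is thereby replaced by $F$. Summing over the signs of the real eigenvalues, we obtain
\[
\int_{X_m}f\Phi\,dx=\frac{\sigma_n}{l!\,m!\,2^m}\int_{(0,\infty)^n}F(a)\sum_\om w(\om)\Phi(\om)\,da .
\]
Here the sum is over the configurations on $H_a$ with the pairs
\[
\{\log a_{l+1},\log a_{l+2}\},\ \dots,\ \{\log a_{n-1},\log a_n\},
\]
and the factor $2^{-m}$ comes from dropping the order inside the pairs.

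There are $n!/(l!\,m!\,2^m)$ ways to choose $m$ disjoint pairs, and $F$ is symmetric. Summing over $m$ and using the value of the total weight from Theorem \ref{rec}, we arrive at
\[
\E\,\Phi(X)=\frac{\sigma_n}{n!}\int_{(0,\infty)^n}F(a)\,Z(H_a)\,\E_{H_a}\Phi(\om)\,da .
\]
Comparison with (\ref{mix1}) gives (ii).
\end{proof}

\begin{corollary}\label{transfer}
Let $\Phi$ and $\Psi$ be continuous functions on $\bbr^n$, and let $A\in GL(n,\bbr)$. If
\[
\E_H\Phi(\ell(\om))\ge\E_H\Psi(h)
\]
for all $n$-element sets $H$, then
\[
\int_{O(n)}\Phi(\ell(uA))\,d_*u\ge\int_{O(n)}\Psi(h(Au))\,d_*u .
\]
If the hypothesis holds with its left-hand side conditioned on $\sgn\om=\sgn\det A$, then the conclusion holds with $SO(n)$ in place of $O(n)$ on the left.
\end{corollary}

\begin{proof}
Let $B$ be uniformly distributed in a small ball around $A$. Let $U$ and $V$ be uniformly distributed on $O(n)$, with $B,U,V$ independent. The matrix $X=UBV$ has a bi-invariant density. It has the same spectrum as $VUB$, and $h(X)=h(BV)$. The condition $\sgn\det X=\sgn\det A$ means that $VU\in SO(n)$. Since each value of $\sgn\om$ has probability $1/2$ for every $H$, conditioning on the sign does not change the law of $H$. Now apply Theorem \ref{mix} and let the radius of the ball tend to zero.
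\end{proof}

\begin{example}{\rm
By (\ref{pairs1}) and Theorem \ref{mix}, the expected number of real eigenvalues of $X$ is
\[
n-2\sum_{j=1}^{n-1}\PP\big(h_j(X)<h_{j+1}(X)\big).
\]
For a standard Gaussian matrix, the variables $e^{2h_j}$ are independent and have the $\chi^2$ distributions with $n-j+1$ degrees of freedom. For $n=2$ and $n=3$ the formula gives $\sqrt2$ and $1+1/\sqrt2$, in agreement with \cite{EKS}.}
\end{example}

\section{The Extreme Exponents}

\begin{lemma}\label{toplem}
Let $\om'$ be as in Theorem \ref{rec}, and put $y_j=\ell_j(\om')$, with $y_2=-\infty$ if $n=2$.

\noindent{\rm(i)} The level $\ell_1(\om)$ has the same law as
\be\label{max}
\max\{h_1,\ (h_1+y_1)/2,\ y_2\}.
\ee

\noindent{\rm(ii)} For $\delta=\pm1$,
\[
\E_H[\ell_1(\om)\mid\sgn\om=\delta]\ge\E_Hh_1 .
\]
\end{lemma}

\begin{proof}
Put $c=h_1$ and $\Phi=\vp(\ell_1)$, where $\vp$ is arbitrary. Let $M$ denote (\ref{max}). We compute $(T_c^s\Phi)(\om')$ in three cases.

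If $c\ge y_1$, the sum in (\ref{T}) is empty, and $T_c^s\Phi=\vp(c)=\vp(M)$.

If $c<y_1=y_2$, then joining $c$ with a single lowers only one level of $\om'$. The top level remains $y_1$, and $T_c^s\Phi=\vp(y_1)=\vp(M)$.

If $c<y_1$ and $y_2<y_1$, then $y_1$ is a single with $\ve(y_1)=1$. Joining $c$ with it makes the top level equal to $M$. Joining $c$ with any other single leaves the top level equal to $y_1$. Hence
\[
T_c^s\Phi=\begin{cases}2\vp(M)-\vp(y_1),&s=s(y_1),\\ \vp(y_1),&s=-s(y_1).\end{cases}
\]

In all cases $T_c\Phi=\vp(M)$, and (i) follows from (\ref{rec1}). For $\vp(t)=t$, all the values of $T_c^s\Phi$ found above are at least $c$, because $2M-y_1\ge c$. So (ii) follows from (\ref{rec2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
We have $h_1(Au)=\log|Av|$, where $v$ is the first column of $u$. Thus (\ref{top}) follows from Lemma \ref{toplem}(ii) and Corollary \ref{transfer}. Integrating it against $\mu$ and using Lemma \ref{rk}, we get $m_1\ge r_1$. By inversion, $\E_H[\ell_n\mid\sgn\om=\delta]\le\E_Hh_n$, which gives $m_n\le r_n$ in the same way.

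By Lemma \ref{toplem}(i), $\E_H\vp(\ell_1)\ge\E_H\vp(h_1)$ for every nondecreasing $\vp$. Together with Corollary \ref{transfer}, this proves (\ref{stoch}).

We may also apply the last inequality to the set $H\setminus\{h_1\}$ and the function $y\mapsto(y-h_1)_+$. By (\ref{max}), this gives
\[
\E_H\ell_1\ge\E_Hh_1+\tfrac12\,\E(y_1-h_1)_+\ge\E_Hh_1+\tfrac12\,\E_H(h_2-h_1)_+ .
\]
Hence, for $O(n)$-invariant $\mu$,
\[
m_1-r_1\ge\frac12\int\!\!\int_{O(n)}\big(h_2(Au)-h_1(Au)\big)_+\,d_*u\,d\mu(A).
\]
Suppose that $A$ is not a multiple of an orthogonal matrix. Take for the first two columns of $u$ right singular vectors of the smallest and of the largest singular value, in this order. Then $h_2(Au)>h_1(Au)$, so the inner integral is positive by continuity. This proves the ``only if'' part of the last assertion. The ``if'' part is obvious.
\end{proof}

\section{Sums of Exponents}

\subsection{Convex functions of the spectrum} We begin with a property of the random ordering. Fix numbers $t_1<t_2$. An element of $H$ is called {\it low} if it is less than $t_1$, and {\it high} if it is greater than $t_2$. An index $j<n$ is a {\it rise} if $h_j$ is low and $h_{j+1}$ is high.

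\begin{lemma}\label{inj}
Let $1\le k\le n-1$. Call a position $j$ marked if either $j\le k$ and $h_j$ is low, or $j>k$ and $h_j$ is high. Let $D$ be the number of marked positions minus the number of rises. Then $D\ge0$, and
\[
\E_HD\ge\PP_H(h_1\ \text{is low and}\ h_n\ \text{is high}).
\]
\end{lemma}

\begin{proof}
Assign to a rise $j$ the position $j$ if $j\le k$, and the position $j+1$ if $j>k$. This is an injection into the set of marked positions, so $D\ge0$.

Call an ordering {\it bad} if $h_1$ is low, $h_n$ is high, and $D=0$. Call it {\it good} if $h_1$ is not low and $D\ge1$. It suffices to map the bad orderings injectively to good ones without decreasing their probability.

In a bad ordering every marked position is assigned to a rise. The position $k+1$ is never assigned, so $h_{k+1}$ is not high. Therefore $h_k$ is not low. It follows that $k\ge2$ and that $h_2$ is high.

Cut $(h_1,\dots,h_k)$ into segments, each of which begins with a low element and contains no other low element. Move that element to the end of its segment. Cut $(h_{k+1},\dots,h_n)$ into segments, each of which ends with a high element and contains no other high element. Move that element to the beginning of its segment.

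Every transposition involved puts a larger number before a smaller one, so (\ref{order}) does not decrease. The segments can be read off from the new ordering, so the map is injective. The new ordering begins with the high element $h_2$. Its position $k+1$ is marked, whence $D\ge1$. Thus it is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix $t\in\bbr$ and set
\[
\psi(c,b)=\min(b-t,\,t-c)_+=\int_0^\infty\one(c<t-\tau,\ b>t+\tau)\,d\tau .
\]
Replacing $c<b$ by two copies of their mean decreases $(b-t)_++(c-t)_+$ by exactly $\psi(c,b)$. Hence Theorem \ref{pairs} gives, for either $\delta$,
\begin{multline*}
\E_H\Big[\sum_j(\ell_j-t)_+\ \Big|\ \sgn\om=\delta\Big]\\
\ge\E_H\Big[\sum_j(h_j-t)_+-\sum_{j<n}\psi(h_j,h_{j+1})-\psi(h_1,h_n)\Big].
\end{multline*}
For $1\le k\le n-1$ we have
\[
\sum_j(h_j-t)_+=\sum_{j\le k}(h_j-t)+\Big[\sum_{j\le k}(t-h_j)_++\sum_{j>k}(h_j-t)_+\Big].
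\]
The last bracket is the integral over $\tau>0$ of the number of marked positions for $t_1=t-\tau$, $t_2=t+\tau$. Integrating Lemma \ref{inj} in $\tau$, we conclude that
\[
\E_H\Big[\sum_j(\ell_j-t)_+\ \Big|\ \sgn\om=\delta\Big]\ge\E_H\sum_{j\le k}(h_j-t).
\]
For $k=0$ this is trivial, and for $k=n$ it holds because $\sum_j\ell_j=\sum_jh_j$.

Apply Corollary \ref{transfer} and Lemma \ref{rk}, and take for $k$ the number of random exponents exceeding $t$. We obtain
\[
\int\sum_j(\ell_j(A)-t)_+\,d\mu(A)\ge\sum_j(r_j-t)_+ .
\]
For affine $\vp$ the assertion of the theorem is an equality, since $\sum_jm_j$ and $\sum_jr_j$ both equal $\int\log|\det A|\,d\mu$. Hence it holds for all convex functions with finitely many linear pieces. A general convex $\vp$ dominates the maximum of its supporting lines at $r_1,\dots,r_n$, and agrees with it at these points. This completes the proof.
\end{proof}

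\subsection{The two largest exponents}

\begin{lemma}\label{two}
For every $H$ we have $\E_H(\ell_1+\ell_2)\ge\E_H(h_1+h_2)$.
\end{lemma}

\begin{proof}
Fix a number $t$ that is not of the form $(b+c)/2$ with $b,c\in H$ (the case $b=c$ included). Let $N=N(\om)$ be the number of levels greater than $t$, and let $\gamma(j)=\min(j,2)$. Put
\[
\nu=\begin{cases}\one(h_1>t)+\one(h_2>t),&h_1>h_2,\\ 2\cdot\one(h_1+h_2>2t),&h_1<h_2.\end{cases}
\]
If $t_0<\min H$, then
\[
\int_{t_0}^\infty\gamma(N)\,dt=\ell_1+\ell_2-2t_0,\qquad\int_{t_0}^\infty\nu\,dt=h_1+h_2-2t_0 .
\]
Let $g=T_{h_1}[\gamma(N)]$. Applying (\ref{rec1}) twice, we see that it suffices to prove
\be\label{goal}
(T_{h_2}g)(\om)\ge\nu
\ee
for every configuration $\om$ on $H\setminus\{h_1,h_2\}$.

Call a single {\it outer} if it exceeds $t$. The number of outer singles is at most $N$ and has the parity of $N$. If $c>t$, every configuration occurring in $(T_c\Phi)(\om)$ has $N(\om)+1$ levels above $t$. If $c<t$ and $\Phi$ depends only on $N$ and on the signed outer singles, then (\ref{T}) becomes
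\be\label{low}
(T_c\Phi)(\om)=(1-\alpha_t(\om))\,\Phi(\om)+\sum_{b>t}\ve(b)\,\Phi(\om^{cb}).
\ee
Here $N(\om^{cb})=N(\om)+1$ for $b>2t-c$, and $N(\om^{cb})=N(\om)-1$ for $t<b<2t-c$.

{\bf Case 1:} $h_1>t$. Then $g=1+\min(N,1)$. If $h_2>t$, then $T_{h_2}g=2=\nu$. Let $h_2<t$, so that $\nu=1$. For $N\le1$, the right-hand side of (\ref{low}) reduces to one value of $g$. For $N\ge2$, it equals $2$. So (\ref{goal}) holds.

{\bf Case 2:} $h_1<t<h_2$. With $v=2t-h_1$, we have
\[
g=(1-\alpha_t)\,\gamma(N)+\alpha_v\,\gamma(N+1)+(\alpha_t-\alpha_v)\,\gamma(N-1).
\]
By Lemma \ref{first}, $T_{h_2}g$ equals $\gamma(N+2)=2$ if $h_2>v$, and $\gamma(N)\ge0$ if $h_2<v$. This is (\ref{goal}).

{\bf Case 3:} $h_1,h_2<t$. Now $\nu=0$. Put $d(b)=\one(b>2t-h_1)$. By (\ref{low}), the values of $g$ are as follows:
\[
\begin{array}{ll}
0,&N=0;\\
2d(b),&N=1,\ \text{outer single}\ b;\\
d(b)+d(b')\in[0,2],&N=2,\ \text{outer singles}\ b>b'\ \text{of opposite signs};\\
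2+d(b)-d(b')\in[2,3],&N=2,\ \text{outer singles}\ b>b'\ \text{of the same sign};\\
2,&\text{in all other cases}.
\end{array}
\]
We use (\ref{low}) again, with $c=h_2$, and write $g_b=g(\om^{cb})$. If $\om$ has at most one outer single, then $T_{h_2}g$ is a value of $g$ and so is nonnegative. If $N\ge4$, then $T_{h_2}g=2$. In the remaining situations $N$ is $2$ or $3$ and equals the number of outer singles. There are four of them.

(a) Two outer singles $b>b'$ of opposite signs. Since $g_b\ge2d(b')$ and $g_{b'}\ge2d(b)$,
\[
T_{h_2}g=g_b+g_{b'}-d(b)-d(b')\ge0 .
\]

(b) Two outer singles $b>b'$ of the same sign. Then
\[
T_{h_2}g=g(\om)+g_b-g_{b'}\ge2+0-2 .
\]

(c) Three outer singles $b>b'>b''$ of the same sign. Then
\[
T_{h_2}g=g_b-g_{b'}+g_{b''}\ge2-3+2 .
\]

(d) Outer singles $b>b'$ of one sign and $b''$ of the other. Then
\[
T_{h_2}g=g_b-g_{b'}+g_{b''}\ge0-2+2 .
\]
This proves (\ref{goal}).
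\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}{\rm(i)}]
For $k=n$, (\ref{DSk}) is an equality. The cases $k=1$ and $k=n-1$ therefore follow from Theorem \ref{main1}. The case $k=2$ follows from Lemma \ref{two}, Corollary \ref{transfer}, and Lemma \ref{rk}. By inversion, $\E_H(\ell_{n-1}+\ell_n)\le\E_H(h_{n-1}+h_n)$, which gives the case $k=n-2$.
\end{proof}

\subsection{An estimate for all $k$}

\begin{lemma}\label{half}
Let $K$ be the set of the $k$ largest elements of $H$. Then
\[
\sum_{b\in K}b-\frac12\ \le\ \E_H(\ell_1+\dots+\ell_k)\ \le\ \sum_{b\in K}b .
\]
\end{lemma}

\begin{proof}
Averaging two entries of a vector cannot increase the sum of its $k$ largest entries. This gives the upper bound.

For the lower bound, consider the $k$ levels that come from the elements of $K$. Their sum is $\sum_{b\in K}b$ minus one half of the sum of $b-c$ over the pairs with $b\in K$, $c\notin K$. By (\ref{pairs1}), the expectation of the latter sum is
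\[
R=\sum_{j=1}^{n-1}\E_H\big[(h_{j+1}-h_j)\,\one(h_j\notin K,\ h_{j+1}\in K)\big].
\]
Interchanging $h_j$ and $h_{j+1}$ multiplies (\ref{order}) by $e^{h_{j+1}-h_j}$. Since $\tau\le e^\tau-1$, the $j$th term of $R$ does not exceed
\begin{multline*}
\PP_H(h_j\in K,\ h_{j+1}\notin K)-\PP_H(h_j\notin K,\ h_{j+1}\in K)\\
=\PP_H(h_j\in K)-\PP_H(h_{j+1}\in K).
\end{multline*}
The sum telescopes, and $R\le1$.
\end{proof}

Since $\sum_{b\in K}b\ge h_1+\dots+h_k$, Theorem \ref{main3}(ii) follows from Lemma \ref{half}, Corollary \ref{transfer}, and Lemma \ref{rk}.

\subsubsection{Remarks and conjectures}${}$\hfil

{\bf 1.} For odd $n$, Theorem \ref{main3} holds for $SO(n)$-invariant measures as well, because $uA$ and $-uA$ have eigenvalues with the same moduli.

{\bf 2.} We conjecture that
\[
\E_H(\ell_1+\dots+\ell_k)\ge\E_H(h_1+\dots+h_k)
\]
for all $H$ and $k$. By Corollary \ref{transfer}, this would give (\ref{DSk}) for all $O(n)$-invariant measures. The first case that we leave open is $n=6$, $k=3$. The difficulty is that the operators $T_c$ do not preserve positivity.

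\section{Appendix}

\subsection{An integral over elliptic matrices} The next lemma expresses an elliptic orbital integral through the Abel transform. It is a form of the classical computation of the elliptic terms in the Selberg trace formula \cite{Se}. We give the proof because the exact constant is essential.

Let $\mathcal E$ be the set of real $2\times2$ matrices with non-real eigenvalues $z,\bar z$, where $\operatorname{Im}z>0$.

\begin{lemma}\label{ell}
Let $n=2$, let $f\ge0$ be bi-invariant, and let $F$ be as in {\rm(\ref{mellin})}. For every Borel function $\psi\ge0$,
\begin{multline}\label{ell1}
\frac1{4\pi}\int_{\mathcal E}\frac{f(y)\,\psi(z)}{|z-\bar z|}\,dy\\
=\int_{a_1>a_2>0}F(a)\int_0^\pi\psi\big(\sqrt{a_1a_2}\,e^{i\theta}\big)\,\kappa\Big(\log\frac{a_1}{a_2},\theta\Big)\,d\theta\,da .
\end{multline}
\end{lemma}

\begin{proof}
Write
\[
y=\begin{bmatrix}p_1+q_1&q_2-p_2\\q_2+p_2&p_1-q_1\end{bmatrix},\qquad dy=4\,dp\,dq .
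\]
When $\det y>0$, put $r^2=\det y=|p|^2-|q|^2$ and $u=|q|^2$. Since $\operatorname{tr}(y'y)=2r^2+4u$, we have $f(y)=g(r,u)$ for some function $g$.

On $\mathcal E$, set $z=re^{i\theta}$ and $\eta=r\sin\theta$. Then
\[
p_1=r\cos\theta,\qquad p_2=\pm\sqrt{u+\eta^2},\qquad dp=\frac{r\eta}{\sqrt{u+\eta^2}}\,dr\,d\theta .
\]
Integration over the direction of $q$ replaces $dq$ by $\pi\,du$. Taking both signs of $p_2$ into account, we find that the left-hand side of (\ref{ell1}) is
\be\label{ell2}
\int_0^\infty\!\!\int_0^\pi\psi(re^{i\theta})\int_0^\infty\frac{g(r,u)\,du}{\sqrt{u+\eta^2}}\;r\,d\theta\,dr .
\ee

On the right-hand side we substitute $a_1=re^{\tau/2}$, $a_2=re^{-\tau/2}$, and $\xi=r\sinh(\tau/2)$. By (\ref{kappa}),
\[
\kappa(\tau,\theta)\,da=\frac{\eta}{\pi(\xi^2+\eta^2)}\;r\,dr\,d\xi .
\]
A triangular matrix with diagonal $a$ and upper entry $t$ has $u=\xi^2+t^2/4$. Hence
\[
F(a)=2\int_{\xi^2}^\infty\frac{g(r,u)\,du}{\sqrt{u-\xi^2}} .
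\]
We change the order of integration and use the formula
\[
\frac2\pi\int_0^{\sqrt u}\frac{\eta\,d\xi}{(\xi^2+\eta^2)\sqrt{u-\xi^2}}=\frac1{\sqrt{u+\eta^2}} .
\]
The result is again (\ref{ell2}).
\end{proof}

\end{document}
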